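\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\K{\mathbb K}
\def\Cc{\mathcal C}
\def\Ec{\mathcal E}
\def\Fc{\mathcal F}
\def\Hc{\mathcal H}
\def\Kc{\mathcal K}
\def\Oc{\mathcal O}
\def\g{\mathfrak g}
\def\p{\mathfrak p}
\def\n{\mathfrak n}
\def\oo{\mathfrak o}
\def\ot{\otimes}
\def\Lot{\otimes^{\mathbf L}}
\def\eps{\varepsilon}
\def\Ab{\overline A}
\def\RG{\mathrm R\Gamma}
\def\Ch{\C[\![\hbar]\!]}
\def\CCh{\C(\!(\hbar)\!)}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ind}{ind}
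\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Parabolic induction for skein modules of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct parabolic induction maps $\Sk_L(M)\to\Sk_G(M)$ between the skein modules of a closed spin 3-manifold, for every reductive group $G$ and every parabolic subgroup with Levi quotient $L$. The maps are defined over rational functions of the quantum parameter, with no completion, and they come directly from the parabolic domain wall. They are transitive, and up to a scalar they are topological invariants. In particular, the $\GL_n$ skein modules of $M$ form a Hall algebra. This answers a question of Gunningham and Safronov. We also show that, after completion, induction identifies the $L$-theory with the $G$-theory with supports on the locus of $P$-local systems, and that it is non-zero at every rigid local system which reduces to $L$.
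\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we construct \emph{parabolic induction} for the skein modules of closed oriented 3-manifolds. Let $G$ be a connected complex reductive group, $P$ a parabolic subgroup, and $L$ its Levi quotient. The quantum character stacks of $G$ and $L$ are related by a domain wall, namely the central tensor category $\Rep_q(P)$. For Borel subgroups, Jordan, Le, Schrader and Shapiro \cite{JLSS} integrated this wall over surfaces, and proposed to view it as a transformation between two four-dimensional field theories. The state spaces of these theories on a closed 3-manifold $M$ are the skein modules $\Sk_L(M)$ and $\Sk_G(M)$. One therefore hopes that sweeping the wall across $M$ gives a linear map between them.

Such a map does not come from a local substitution of labels, since the irreducible representations of $L$ do not extend to $G$. Gunningham and Safronov \cite{GS} recently obtained one between \emph{completed} generic skein modules. They identify these with Donaldson--Thomas cohomology groups, and transport the Hall induction of Kinjo, Park and Safronov \cite{KPS}. In general the completed module is only known to be a quotient of the generic skein module, and their identification depends on a Heegaard splitting and on further choices. They leave open the following problem, which is the subject of this paper.
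\begin{quote}
\emph{Can parabolic induction be defined in skein-theoretic terms, and does it exist before completion?}
\end{quote}
We answer both parts affirmatively. The rest of the introduction states the results and explains the construction.

\subsection{Induction maps and the Hall algebra}
Let $t$ be a root of $q$ over which the braiding is defined, and put
\[
\hbar=t-1,\qquad \Lambda=\C[t]_{(\hbar)},\qquad \K=\C(t).
\]
We write $\Sk_G(M)$ for the skein module over $\Lambda$. The generic skein module is $\Sk_G(M)\ot\K$. Throughout, $M$ is closed, connected and oriented, so it admits a spin structure.

\begin{theorem}\label{thm:main}
Fix a spin structure on $M$. For every standard parabolic subgroup $P\subset G$, Definition~\ref{def:ind} gives a $\Lambda$-linear map
\[
\ind_P\colon\Sk_L(M)\longrightarrow\Sk_G(M)
\]
with the following properties.
\begin{enumerate}
\item Up to a unit of $\Lambda$, it depends only on $P$ and the spin manifold $M$.
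\item If $P'\subset P$, then $\ind_P\circ\ind_{P'\cap L}=\ind_{P'}$ up to a unit of $\Lambda$.
\item For $M=S^3$ it is an isomorphism.
\end{enumerate}
\end{theorem}

The spin structure is not needed when the modular character of $P$ is a square, as happens for the Borel subgroup of a simply connected group.

\begin{cor}\label{cor:hall}
The maps $\Sk_{\GL_a}(M)\ot\Sk_{\GL_b}(M)\to\Sk_{\GL_{a+b}}(M)$ can be normalized so that
\[
\mathbf H(M)=\bigoplus_{a\ge0}\Sk_{\GL_a}(M)
\]
is a unital associative $\Lambda$-algebra.
\end{cor}

\subsection{Construction via the domain wall}
Choose a Heegaard splitting of genus $g$, and let $\Sigma$ be the Heegaard surface with a disk removed. The two handlebodies give modules $N_{1,G}$ and $N_{2,G}$ over the internal skein algebra $A_G$ of $\Sigma$, and $\Sk_G(M)$ is the invariant part of their tensor product \cite{GJS}. Placing the wall along $\Sigma$ gives an $(A_G,A_L)$-bimodule $\Delta$, which quantizes $P^{2g}$.

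The main step is to push the wall through each handlebody. Let $n=\dim G/P$. We produce morphisms
\[
\tau\colon N_{1,L}[gn]\longrightarrow N_{1,G}\Lot_{A_G}\Delta,\qquad
\theta\colon\Delta\ot_{A_L}N_{2,L}\longrightarrow N_{2,G}[gn],
\]
each canonical up to a unit. Each exists only in the derived category, but their shifts cancel, so that together they act on ordinary skein modules.

\subsection{Reducible local systems}
Our remaining results describe the image of induction. Write $R_G=\Hom(\pi_1M,G)$. The $\hbar$-adic completion of $N_{1,G}\Lot_{A_G}N_{2,G}$ localizes to a complex of sheaves $\Kc_G$ on $R_G$. Its sections are graded by a cocharacter defining $P$, and we indicate the part of degree zero by a subscript.

\begin{theorem}\label{thm:supports}
The morphisms $\tau$ and $\theta$ give a quasi-isomorphism
\[
\RG(R_L,\Kc_L)\xrightarrow{\ \sim\ }\RG_{R_P}(R_G,\Kc_G)_0 .
\]
Under it, the completion of induction is the map which forgets supports.
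\end{theorem}

Call $\rho\in R_G$ \emph{rigid} if it is completely reducible and $H^1(M;\g_\rho)=0$.

\begin{theorem}\label{thm:rigid}
For rigid $\rho$, localization at the orbit of $\rho$ defines a $\Lambda$-linear functional $z_\rho\colon\Sk_G(M)\to\Ch$ with $z_\rho(\emptyset)=1$, which is evaluation at $\rho$ modulo $\hbar$. We have
\[
z_\rho\circ\ind_P=\sum_\sigma c_\sigma z_\sigma,\qquad 0\ne c_\sigma\in\Ch,
\]
where $\sigma$ runs over the $L$-conjugacy classes in $R_L$ which are $G$-conjugate to $\rho$.
\end{theorem}

For example, the Hall algebra of a hyperbolic rational homology sphere surjects, after extending scalars, onto a skew polynomial ring with one generator in each positive degree.

\subsection{Relation to earlier work}
Skein modules of 3-manifolds containing parabolic walls were defined in \cite{BJ,BGJV}. Those are vector spaces attached to a fixed position of the wall, whereas our maps move it. The restriction of skeins on a framed surface in Section~\ref{sec:framings} goes back to Jaeger and Turaev \cite{Jae,Tur}, and is interpreted through defects in \cite{GG}. The subquotient $\Ab$ below is the one used in the theory of category $\Oc$, see \cite{BLPW}.

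Theorem~\ref{thm:supports} is modelled on Braden's hyperbolic localization \cite{Bra} and its Donaldson--Thomas version in \cite{KPS}, although the proof uses neither. When the whole character stack is finite and smooth, freeness of the completed skein module, which amounts to the existence of the functionals $z_\rho$, is \cite[Theorem 5.4]{GS}.

\subsection{Outlook}
Several questions are not settled here.
\begin{itemize}
\item We do not prove that the completion of $\ind_P$ equals the map of \cite{GS}. Such a comparison would require fixing the choices in their isomorphism.
\item We do not prove a functional equation relating different parabolics with the same Levi subgroup, nor any commutativity of $\mathbf H(M)$.
\item We do not treat manifolds with boundary, or roots of unity other than $1$.
\end{itemize}

\subsection*{Outline}
Section~\ref{sec:wall} constructs the wall bimodule. Section~\ref{sec:torus} contains the main computation, which concerns the solid torus. In Section~\ref{sec:heegaard} we pass to arbitrary handlebodies and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:hall}. Section~\ref{sec:supports} proves Theorems~\ref{thm:supports} and~\ref{thm:rigid}, and Section~\ref{sec:examples} gives examples.

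\section{Internal skein algebras and the parabolic wall}\label{sec:wall}

\subsection{Quantum parabolic subgroups}
Fix $T\subset B\subset P$, and regard $L$ as a subgroup containing $T$. Equip the character lattice $X$ of $T$ with a Weyl-invariant positive definite form with values in $\frac1m\Z$, such that $(\alpha,\alpha)\in2\Z$ for all roots. Put $t=q^{1/m}$. We use the same form for $L$, and the standard form for general linear groups.

Let $U$ be the $\Lambda$-form of the quantum group generated by $E_i$, $F_i$, $K_\mu$ and $(K_\mu-1)/\hbar$, for $\mu\in X$. Let $\Cc_G$ be the ribbon category of finite direct sums of the lattices $V(\lambda)=Uv_\lambda$ in the simple modules, and let $\Rep_q(G)$ consist of the modules $\bigoplus V(\lambda)\ot M_\lambda$, with $M_\lambda$ any $\Lambda$-module. We choose conventions so that the braiding in which $V$ passes over $W$ is
\begin{equation}\label{eq:braiding}
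\beta_{V,W}=\mathrm{flip}\circ q^{(\mathrm{wt},\mathrm{wt})}\circ\sum_{\nu\ge0}\Theta_\nu,\qquad\Theta_\nu\in U^-_{-\nu}\ot U^+_\nu .
\end{equation}
Thus weights are raised on the lower strand.

Choose a cocharacter $\eta$ which vanishes on the simple roots of $L$ and is positive on the other simple roots. It turns every $X$-grading into a $\Z$-grading. The word \emph{degree}, without an adjective, always refers to this grading. Let $\n$ be the nilradical of $\p$, let $\delta$ be the sum of its roots, and put
\[
n=\dim\n,\qquad d=\deg\delta.
\]

Let $U_L\subset U_P\subset U$ be the Hopf subalgebras attached to $L$ and $P$. We have triangular decompositions $U=U(\n^-)\ot U_P$ and $U_P=U(\n)\ot U_L$. Over $\K$, the trivial right $U_P$-module has a minimal graded resolution
\begin{equation}\label{eq:kostant}
X_\bullet\ot_{U_L}U_P\longrightarrow\K,\qquad X_i=\Tor_i^{U(\n)}(\K,\K),
\end{equation}
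in which the $X_i$ are integrable $U_L$-modules. By the PBW filtration, the weights of $X_i$ are among those of $\bigwedge^i\n$. Hence $X_i$ has degrees $<d$ for $i<n$, it is a line of degree $d$ for $i=n$, and it vanishes for $i>n$.

Let $\Fc_G=\bigoplus V(\lambda)\ot V(\lambda)^\vee$ be the Hopf algebra of matrix coefficients $c_{v,\xi}(u)=\xi(uv)$. We picture a matrix coefficient as a strand with two \emph{ends}. The algebra $U$ acts on each end, and $\deg c_{v,\xi}=\deg v+\deg\xi$. Let $\Fc_P$ be the Hopf algebra of restrictions of matrix coefficients to $U_P$.

\begin{lemma}\label{lem:FP}
The kernel $I$ of $\Fc_G\to\Fc_P$ is generated by $(\Fc_G)_{>0}$, both as a left ideal and as a right ideal. The algebra $\Fc_P$ has degrees $\le0$, its part of degree zero is $\Fc_L$, and $\Fc_P/\hbar=\Oc(P)$.
\end{lemma}

\begin{proof}
Since $U_P$ has degrees $\ge0$, coefficients of positive degree lie in $I$. Let $I'$ be the two-sided ideal they generate. By \eqref{eq:braiding}, sliding a strand under another one does not lower its degree, so they generate $I'$ on either side.

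Let $c_{w,\xi}\in I$, with $w\in W\in\Cc_G$. Choose a character $\lambda$ of $L$ which is very large on the simple coroots outside $L$, and let $v$ be the highest weight vector of the parabolic Verma module $M(\lambda)$. The functional $\xi'=\eps\ot\xi$ on
\[
W\ot M(\lambda)\cong U(\n^-)\ot(W\ot v)
\]
vanishes on $U(w\ot v)$. It descends to $W\ot V(\lambda)$, because $M(\lambda)$ and $V(\lambda)$ agree in arbitrarily many top degrees. Write $\xi'=\xi\ot v^*+\sum\xi_j\ot\zeta_j$ with $\zeta_j(v)=0$. Each $c_{v,\zeta_j}$ has positive degree, so the equation $c_{w\ot v,\xi'}=0$ gives $c_{w,\xi}c_{v,v^*}\in I'$. The antipode identity shows that $c_{v,v^*}$ is invertible modulo $I'$. Hence $I=I'$.

The remaining claims follow, since every simple $L$-module occurs in a $G$-module, and the functions of positive degree on $G$ cut out $P$.
\end{proof}

Let $\mathcal R\subset\Fc_P$ be the space of $U_L$-invariants at one end. It is stable under $U_L$ at both ends. It embeds in the graded dual of $U(\n)$, so it is free of finite rank in each degree. By the fundamental theorem of Hopf modules, multiplication in either order gives
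\begin{equation}\label{eq:radford}
\mathcal R\ot\Fc_L\cong\Fc_P.
\end{equation}

Let $\Rep_q(P)$ be the category of $\Fc_P$-comodules. For $V\in\Rep_q(G)$, $Y\in\Rep_q(P)$ and $W\in\Rep_q(L)$, formula \eqref{eq:braiding} defines natural isomorphisms $\beta_{V,Y}$ and $\beta_{Y,W}$ in $\Rep_q(P)$. In the second one, only the terms belonging to $L$ survive. This is the central structure of \cite{JLSS}.

We shall pass between $\K$ and $\Lambda$ by means of the following observation.

\begin{lemma}\label{lem:flat}
Let $C$ be a complex of torsion-free $\Lambda$-modules whose cohomology groups are finitely generated over a Noetherian $\Lambda$-algebra. If at most one of the groups $H^i(C/\hbar)$ is non-zero, then every $H^i(C)$ is torsion-free, and $H^i(C)/\hbar=H^i(C/\hbar)$.
\end{lemma}

\begin{proof}
The torsion of $H^i(C)$ is killed by a power of $\hbar$. If it were non-zero, then $\hbar$ would have both a kernel and a cokernel on $H^i(C)$. Both $H^{i-1}(C/\hbar)$ and $H^i(C/\hbar)$ would then be non-zero.
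\end{proof}

\subsection{Recollection about internal skeins}
Let $\Sigma$ be an oriented surface of genus $g$ with one boundary circle, carrying a gate. The \emph{internal skein algebra} $A_G$ is the algebra in $\Rep_q(G)$ spanned by ribbon graphs in $\Sigma\times[0,1]$ which end at the gate, with vectors attached to their endpoints. In a product $xy$, the graph $x$ lies above $y$ and its endpoints lie to the left. We drop the subscript $G$ when no confusion can arise. We use the following facts from \cite{BBJ,Coo,GJS}.

\begin{enumerate}
\item[(S1)] Present $\Sigma$ as a disk with bands $a_1,b_1,\dots,a_g,b_g$, the ends of each pair being in the order $a,b,a,b$. Running one strand through each band, without crossings, identifies $A$ with $\Fc_G^{\ot2g}$. The product is
\[
xy=\mu\big(J(x\ot y)\big).
\]
Here $\mu$ multiplies matrix coefficients band by band, and $J$ is a composite of braidings in each of which an end of $x$ passes over an end of $y$. In particular $A/\hbar=\Oc(G^{2g})$.

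\item[(S2)] Let $O_a$ and $O_b$ be the subalgebras carried by the $a$-bands and the $b$-bands. Multiplication identifies both $O_a\ot O_b$ and $O_b\ot O_a$ with $A$. The \emph{standard handlebody}, in which the $a_i$ bound disks, has internal skein module
\[
N=A\ot_{O_a}\Lambda\qquad\text{or}\qquad N^r=\Lambda\ot_{O_a}A,
\]
according as it lies below or above $\Sigma$. Here $O_a$ acts on $\Lambda$ by the counit $\eps$. Any other handlebody is obtained from it by a diffeomorphism of $\Sigma$. Boundary connected sums give braided tensor products.

\item[(S3)] For a Heegaard splitting $M=H_1\cup H_2$, with right module $N_1$ and left module $N_2$, gluing of skeins gives $(N_1\ot_AN_2)^U\cong\Sk_G(M)$.
\end{enumerate}

A \emph{vacuum vector} in an $A$-module is a vector on which $O_a$ acts by $\eps$. The closed loops along $a_i$ act on the Peter--Weyl summands of $N=\Fc_G^{\ot g}$ by central characters, and these distinguish highest weights. So the vacuum vectors of $N$ are the multiples of the empty skein, and likewise for $N^r$. Hence
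\begin{equation}\label{eq:end}
\End_A(N)=\End_A(N^r)=\Lambda.
\end{equation}

The algebras $\Fc_G$ and $A$ are Noetherian. Over $\K$ this is in \cite{BG,BFR}, and the proofs work over $\Lambda$, as follows. The algebra $\Fc_G$ has finitely many generators which commute up to powers of $t$, modulo lower terms. It therefore has a filtration whose associated graded algebra is a quotient of a quantum affine space \cite[I.8.17--18]{BG}, \cite{GZ}. Next, filter $A$ by the highest weights in the bands, and then by $\sum_j j\,\mathrm{ht}(\mathrm{wt}_j)$, where $\mathrm{wt}_j$ is the weight at the $j$-th end. This removes the terms $\Theta_\nu$, $\nu\ne0$, between different ends, and turns a crossing at a common end into a scalar. What remains is a bicharacter twist of $(\operatorname{gr}\Fc_G)^{\ot2g}$, which has generators of the same kind.

\subsection{The wall bimodule}

\begin{defn}
The \emph{wall bimodule} is $\Delta=A/AA_{>0}$. Its part of degree zero is the algebra $\Ab=A_0/(A_0\cap AA_{>0})$, which acts on $\Delta$ by right multiplication.
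\end{defn}

This definition uses no presentation of $\Sigma$. The next proposition shows that $\Delta$ is spanned by $P$-coloured skeins on $\Sigma$.

\begin{prop}\label{prop:wall}
Restriction of matrix coefficients gives $\Delta\cong\Fc_P^{\ot2g}$, and an isomorphism of algebras $\Ab\cong A_L$. The right $\Ab$-module $\Delta$ is freely generated by $\mathcal R^{\ot2g}$. In particular, it has finite rank in each degree.
\end{prop}

\begin{proof}
The kernel of $\Fc_G^{\ot2g}\to\Fc_P^{\ot2g}$ is an ideal for $\mu$, and is stable under $U_P$ at every end. By (S1) and \eqref{eq:braiding}, it is a left ideal of $A$, and it contains $A_{>0}$. Conversely, by Lemma~\ref{lem:FP} it is spanned by elements $\mu(x\ot y)$ with $\deg y>0$. Such an element equals $\sum x'y'$, where $\sum x'\ot y'=J^{-1}(x\ot y)$, and here $\deg y'\ge\deg y$. So the kernel is $AA_{>0}$.

If $\deg y=0$, then the terms of $J$ which raise the degree of $y$ give zero in $\Delta$. Hence the right action is $xy=\mu(J_L(x\ot y))$, where $J_L$ is the corresponding operator for $L$. This identifies $\Ab$ with $A_L$. Since $J_L$ is an automorphism of $\mathcal R^{\ot2g}\ot\Fc_L^{\ot2g}$, freeness follows from \eqref{eq:radford}.
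\end{proof}

\subsection{Framings and spin structures}\label{sec:framings}
The isomorphism $\Ab\cong A_L$ is not equivariant for the mapping class group, because the pivotal elements of $G$ and $L$ differ by $K_\delta^{\pm1}$. We now determine the discrepancy.

Let $f$ be a framing of $\Sigma$ which is standard at the gate. Regard crossings as coupons, so that skeins become planar graphs in $\Sigma$, taken modulo isotopy and relations in disks. Relative to $f$, such a graph can be drawn using upright coupons, cups and caps. Restrict each of these morphisms to $L$. Restriction is monoidal, so this respects relations in disks and defines a linear map
\[
\pi_f\colon A_G\longrightarrow A_L,
\]
which is natural for diffeomorphisms of framed surfaces.

For the blackboard framing $f_0$ of the presentation (S1), each band contains a single cap, and $\pi_{f_0}$ is restriction of matrix coefficients. Other framings have the form $f_0+c$ with $c\in H^1(\Sigma;\Z)$. Each extra turn of a strand inserts $K_\delta^{\pm1}$. So, with a suitable sign convention,
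\[
\pi_{f_0+c}=\kappa_c\circ\pi_{f_0},
\]
where $\kappa_c$ inserts $K_\delta^{c(\gamma)}$ in the band with core $\gamma$. As $K_\delta$ is central and grouplike in $U_L$, the map $\kappa_c$ is an equivariant algebra automorphism of $A_L$. Thus every $\pi_f$ induces an algebra isomorphism $\Ab\cong A_L$.

\begin{lemma}\label{lem:spin}
\leavevmode
\begin{enumerate}
\item If $f$ and $f'$ induce the same spin structure, then $\pi_{f'}$ and $\pi_f$ differ by conjugation by an invariant unit of $A_L$.
\item If the spin structure of $f$ extends over the standard handlebody, then $\pi_f^*N_L\cong\pi_{f_0}^*N_L$ as equivariant $\Ab$-modules. The same holds for $N_L^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
A simple closed curve coloured by the character $\delta$ is a unit of $A_L$. The double braiding with this character is $K_\delta^2$. Hence conjugation by the curve is $\kappa_{\pm2c}$, where $c$ is its Poincar\'e dual. This proves (1), since $f'-f$ is even.

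In (2), the class $f-f_0$ is even on each $a_i$. Write it as $2c+c'$, with $c'(a_i)=0$ for all $i$. Then $\kappa_{2c}$ is inner, and $\kappa_{c'}$ fixes $O_a$ pointwise.
\end{proof}

\begin{remark}
If $\delta/2\in X$, then every $\kappa_c$ is inner, and all references to spin structures below may be dropped.
\end{remark}

\section{The wall and the solid torus}\label{sec:torus}

In this section $g=1$. We use the standard handlebody and the framing $f_0$, and we put $D=\Delta\ot_{A_L}N_L$.

\subsection{The Heisenberg double}
Identify $N$ with $\Fc_G$ by means of the $b$-band, and let $U$ act on the first end. Let $m_x$ be the operator which adds a strand $x$ on the inner side of the band, without crossings. In this section we give $\Fc_G$ the product $x\cdot h=m_x(h)$, and we give $U$ the opposite coproduct. Then $\Fc_G$ is a $U$-module algebra, and the \emph{Heisenberg double} $\Hc=\Fc_G\rtimes U$ acts faithfully on $N$.

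An $\Hc$-module on which $U$ acts integrably is a Hopf module. It is therefore freely generated over $\Fc_G$ by its invariants. The comparison of $A$ with $\Hc$ is due to Alekseev \cite{Ale}, see also \cite{VV,BFR}; we prove the form that we need.

\begin{lemma}\label{lem:heis}
The action on $N$ defines a graded homomorphism $A\to\Hc$ with the following properties.
\begin{enumerate}
\item It maps $O_a$ to $U$, preserving counits, and it maps $x\in O_b$ to $m_x$ modulo $\hbar$. Moreover $A\ot_{O_a}U\cong\Hc$.
\item Over $\K$, the algebra $\Hc$ is flat over $A$ on both sides, and
\[
\Hc=U^0A=AU^0\cong U\ot_{O_a}A.
\]
\item Over $\K$, the modules $N$ and $N^r$ are simple.
\end{enumerate}
\end{lemma}

\begin{proof}
After sliding across the meridian disk, an arc $x\in O_a$ encircles the first end of the $b$-band. It therefore acts by the element $\Phi(x)\in U$ obtained by pairing $x$ with one leg of the double braiding.

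An arc $x\in O_b$ reaches the inner side of the band by moving both of its ends over that first end. So it acts by $\sum m_{x'}u$, where $x\ot1\mapsto\sum x'\ot u$ is the $R$-matrix acting on $O_b\ot U$. This operator is right $U$-linear and invertible, and it is the identity modulo $\hbar$. Since $A=O_b\ot O_a$, this proves (1).

Now work over $\K$. By the theorem of Joseph and Letzter \cite[\S7.1]{Jos}, the map $\Phi$ is injective. Its image is generated, under the adjoint action, by the multiplicative set $S=\{K_{\pm2\lambda}:\lambda\text{ dominant}\}$, where the sign is fixed by conventions. Consequently
\[
U=\bigoplus_{\mu\in X/2X}O_a[S^{-1}]K_\mu .
\]
Conjugation by $U^0$ is diagonalizable on $\Hc$, and $S$ already separates its eigenspaces. The subspace $S^{-1}A$ is stable under $y\mapsto s^{-1}ys$ for $s\in S$, so it is normalized by $U^0$. The same holds for $AS^{-1}$. Hence the two coincide, and form an Ore localization of $A$. By (1),
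\[
\Hc=\bigoplus AS^{-1}K_\mu=\bigoplus K_\mu S^{-1}A,
\]
which gives (2).

An $A$-submodule of $N$ is stable under $S$, hence under $U^0$, and hence under $\Hc$. As the invariants of $N$ form a line, $N$ is simple. The same argument applies to $N^r=\K\ot_U\Hc$.
\end{proof}

\subsection{The fundamental class of $P$}
Put $\Hc_P=\Fc_G\rtimes U_P$. Taking the vectors killed by $I$ is a functor from $\Hc_P$-modules to $(\Fc_P\rtimes U_P)$-modules. Let $\Ec$ be the value of its derived functor on $\Fc_G$. Since $\Hc_P$ is flat over $\Fc_G$, the underlying complex is $\RHom_{\Fc_G}(\Fc_P,\Fc_G)$.

\begin{lemma}\label{lem:E}
We have $\Ec\cong\Fc_P\,e[-n]$, where $e$ is a $U_P$-invariant class of degree $-d$. Modulo $\hbar$, the class $e$ generates $\Ext^n_{\Oc(G)}(\Oc(P),\Oc(G))$.
\end{lemma}

\begin{proof}
Since $\Fc_G$ is Noetherian, $\Fc_P$ has an equivariant resolution by modules $\Fc_G\ot Y$, with $Y\in\Rep_q(P)$ free of finite rank. So each $H^i(\Ec)$ is an $\Fc_P$-comodule. It is thus a Hopf module, and has the form $\Fc_P\ot W^i$.

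We use the following theorem of Lu, Wu and Zhang \cite{LWZ}. Suppose that a Hopf algebra $F$ over a field $k$ has a filtration whose associated graded algebra is connected, Noetherian, and has enough normal elements. Then $F$ is Artin--Schelter Gorenstein; in particular $\bigoplus_i\Ext^i_F(k,F)$ is one-dimensional. Quotients of quantum affine spaces have enough normal elements, so the theorem applies over $\K$ to $\Fc_G$ and to its quotient $\Fc_P$. From
\[
\RHom_{\Fc_P}(\K,\Ec\ot\K)=\RHom_{\Fc_G}(\K,\Fc_G\ot\K)
\]
we deduce that $\bigoplus_iW^i\ot\K$ is one-dimensional.

Modulo $\hbar$, the complex $\Ec$ is the determinant of the normal bundle of $P\subset G$, placed in cohomological degree $n$. The groups $H^i(\Ec)$ are finitely generated right $\Fc_G$-modules. By Lemma~\ref{lem:flat}, all the $W^i$ are torsion-free and $W^n/\hbar\ne0$. Therefore $W^n\cong\Lambda$, and the other $W^i$ vanish. The degree of the generator is read off modulo $\hbar$.
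\end{proof}

\subsection{The computation at generic $q$}

\begin{prop}\label{prop:generic}
Over $\K$, the following hold.
\begin{enumerate}
\item The complex $N^r\Lot_A\Delta$ is acyclic in degrees $>d$, and its part of degree $d$ is isomorphic to $N_L^r[n]$.
\item We have $\Ext^i_A(\Delta,N)=0$ for $i<n$. The $A_L$-module $\Ext^n_A(\Delta,N)$ is isomorphic to $N_L$, placed in degree $-d$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y=\Fc_P\ot U_L$, a cyclic $\Hc_P$-module. The induced module $\Hc\ot_{\Hc_P}Y=U\ot_{U_P}Y$ has degrees $\le0$. By Lemma~\ref{lem:FP}, it is the quotient of $\Hc$ by a left ideal generated in positive degrees. Since $\Hc_{>0}=U^0A_{>0}$, we obtain
\[
\Hc\ot_A\Delta=\Hc/\Hc\Hc_{>0}=\Hc\ot_{\Hc_P}Y.
\]
The part of degree zero is the Heisenberg double $\Hc_L=\Fc_L\rtimes U_L$, which acts on the right. The resulting homomorphism $\Ab\to\Hc_L$ satisfies $\Hc_L=U^0\Ab=\Ab U^0$.

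By Lemma~\ref{lem:heis},
\[
N^r\Lot_A\Delta=\K\Lot_U(\Hc\ot_A\Delta)=\K\Lot_{U_P}Y.
\]
Since $Y$ is free over $U_L$, the resolution \eqref{eq:kostant} computes this by a complex of integrable right $U_L$-modules $X_\bullet\ot\Fc_P$. That complex vanishes in degrees $>d$, and in degree $d$ it is $(X_n\ot\Fc_L)[n]$. Similarly,
\[
\RHom_A(\Delta,N)=\RHom_{\Hc_P}(Y,\Fc_G)=\RHom_{U_P}(U_L,\Ec).
\]
By Lemma~\ref{lem:E}, this has no cohomology below $n$, and its $n$-th cohomology is $\Fc_P^{U(\n)}e=\Fc_Le$.

In both cases we have obtained an $\Hc_L$-module which is integrable over $U_L$, and whose invariants form a line. Let $v$ span this line. Then $v$ generates the module over $\Hc_L$. It also generates it over $\Ab$, because $U^0$ acts on $v$ by scalars. Elements of $O_a$ of degree zero act through $U_L$, compatibly with counits. Hence $v$ is a vacuum vector for $\Ab=A_L$. The module is thus a non-zero quotient of $N_L^r$, respectively of $N_L$, and these are simple by Lemma~\ref{lem:heis} applied to $L$.
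\end{proof}

\subsection{The computation over $\Lambda$}

\begin{prop}\label{prop:integral}
Over $\Lambda$, the following hold.
\begin{enumerate}
\item Part (1) of Proposition~\ref{prop:generic} remains true.
\item We have $\Ext^i_A(D,N)=0$ for $i<n$, and $\Ext^n_A(D,N)$ is free of rank one. It has a generator $\theta$ whose reduction modulo $\hbar$, restricted to the $O_b/\hbar$-submodule $\Oc(P)\subset D/\hbar$ generated by the empty skein, is the reduction of $e$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Resolve $N^r$ by finitely generated graded free modules. By Proposition~\ref{prop:wall}, each graded piece of $N^r\Lot_A\Delta$ is then a complex of finitely generated free $A_L$-modules. Modulo $\hbar$ its homology is
\[
\Tor_\bullet^{\Oc(G)}(\C,\Oc(P))\ot\Oc(P)=\textstyle\bigwedge^\bullet(\g/\p)^*\ot\Oc(P).
\]
This vanishes in degrees $>d$, and in degree $d$ it is $\Oc(L)[n]$. Lemma~\ref{lem:flat} and Proposition~\ref{prop:generic} now give the vanishing over $\Lambda$. They also show that the part of degree $d$ is $W[n]$, where $W$ is torsion-free, $W/\hbar\cong\Oc(L)$ and $W\ot\K\cong N^r_L\ot\K$.

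A non-zero vacuum vector generates $W\ot\K$. It cannot be infinitely divisible in $W$, since $W/\hbar\ne0$. Choose one outside $\hbar W$. The resulting map $N_L^r\to W$ is non-zero modulo $\hbar$, and hence injective modulo $\hbar$, as $\Oc(L)$ is a domain. Its cokernel is thus both torsion and torsion-free, so the map is an isomorphism.

(2) We have $\RHom_A(D,N)=\RHom_{A_L}(N_L,\RHom_A(\Delta,N))$. So over $\K$ the groups $\Ext^i_A(D,N)$ vanish for $i<n$, and have dimension one for $i=n$. Modulo $\hbar$ they also vanish for $i<n$, because the support of $D/\hbar$ meets the smooth support $1\times G$ of $N/\hbar$ in codimension $n$. Hence, over $\Lambda$, they are torsion-free for $i\le n$. It remains to construct a class with the stated reduction, which is non-zero.

The invariant class $e$ defines an element of
\[
\Ext^n_{\Hc_P}(\Fc_P,\Fc_G)=\Ext^n_\Hc(\Hc\ot_{\Hc_P}\Fc_P,N).
\]
The module $\Hc\ot_{\Hc_P}\Fc_P$ has degrees $\le0$, and its generator is $U_P$-invariant. So this generator is killed by $A_{>0}$, and is a vacuum vector for $\Ab$. It therefore defines an $A$-linear map $D\to\Hc\ot_{\Hc_P}\Fc_P$. Let $\theta$ be the pullback of $e$. Modulo $\hbar$, an element $x\in O_b$ acts by $m_x$, and our map restricts on $\Oc(P)$ to the inclusion of $\Fc_P/\hbar$. So $\theta$ has the required reduction.
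\end{proof}

\section{Induction via Heegaard splittings}\label{sec:heegaard}

\subsection{Handlebodies of higher genus}
Let $\Sigma$ be the boundary connected sum of $\Sigma'$ and $\Sigma''$, so that $A$ is the braided tensor product of $A'$ and $A''$. If $Y'$ and $Y''$ are left modules over $A'$ and $A''$ in $\Rep_q(P)$, then $A$ acts on $Y'\ot Y''$ by means of $\beta_{A'',Y'}$. By (S1) and Proposition~\ref{prop:wall}, we have $\Delta=\Delta'\ot\Delta''$, and the right action of $A_L$ uses $\beta_{\Delta'',A_L'}$. Hence, for a boundary connected sum of handlebodies, the modules $D=\Delta\ot_{A_L}N_L$ satisfy $D\cong D'\ot D''$.

As our algebras are Noetherian, $N^r$ has an equivariant resolution $C$ with terms $V\ot A$, where $V\in\Cc_G$. Likewise $D$ has an equivariant resolution $Q$ with terms $A\ot Y$, where $Y\in\Rep_q(P)$ is free of finite rank. Tensor products of such resolutions are again of this form. The map $\beta_{C'',Y'}$ gives
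\begin{equation}\label{eq:kunneth1}
(C'\ot C'')\ot_A(Y'\ot Y'')\cong(C'\ot_{A'}Y')\ot(C''\ot_{A''}Y'').
\end{equation}
For $Y'=\Delta'$ and $Y''=\Delta''$, naturality of $\beta$ shows that the right side is the braided tensor product of right modules over $A_L'$ and $A_L''$.

The complex $\Psi=\Hom_A(Q,N)$ lies in $\Rep_q(P)$, and has an equivariant evaluation map $Q\ot\Psi\to N$. Consider the composite
\begin{equation}\label{eq:kunneth2}
Q'\ot Q''\ot\Psi''\ot\Psi'\longrightarrow Q'\ot N''\ot\Psi'\xrightarrow{\ \beta\ }Q'\ot\Psi'\ot N''\longrightarrow N'\ot N''.
\end{equation}
It is $A$-linear by naturality of $\beta$. The induced map $\Psi''\ot\Psi'\to\Psi$ is an isomorphism, since on each term it is a braiding.

\begin{theorem}\label{thm:handlebody}
Consider a handlebody of genus $g$ bounding $\Sigma$, and a framing $f$ whose spin structure extends over it. Identify $\Ab$ with $A_L$ by $\pi_f$, and let $Z=P^{2g}\subset G^{2g}$.
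\begin{enumerate}
\item The complex $N^r\Lot_A\Delta$ is acyclic in degrees $>gd$. There is an isomorphism $\tau$ from $N_L^r[gn]$ onto its part of degree $gd$, unique up to a unit. On homology, $\tau$ is $U_P$-equivariant up to the character $g\delta$.
\item We have $\Ext^i_A(D,N)=0$ for $i<gn$, and $\Ext^{gn}_A(D,N)$ is free on one generator $\theta$, on which $U_P$ acts by the character $-g\delta$.
\item Modulo $\hbar$, the class $\theta$ corresponds to a map to local cohomology
\[
D/\hbar\longrightarrow H^{gn}_Z(N/\hbar),
\]
which carries the part of degree $0$ bijectively onto the part of degree $-gd$.
\end{enumerate}
\end{theorem}

\begin{proof}
By naturality and Lemma~\ref{lem:spin}, we may assume that the handlebody is standard and $f=f_0$. In (3), note that $\RG_Z(N/\hbar)$ is the local cohomology of $\Oc(G^g)$ along $P^g$. It is concentrated in cohomological degree $gn$, so $\theta$ does correspond to a map as stated. It has degrees $\le-gd$, and its top part is the determinant of the normal bundle, restricted to $L^g$.

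For $g=1$, everything except equivariance follows from Proposition~\ref{prop:integral}, Lemma~\ref{lem:E} and \eqref{eq:end}. The line of vacuum vectors in the top degree is stable under $U_L$, and it is killed by the elements of $U_P$ of positive degree. The group $\Ext^n_A(D,N)$ is also a $U_P$-module of rank one. Their weights are read off modulo $\hbar$.

The general case follows by induction from \eqref{eq:kunneth1}, \eqref{eq:kunneth2} and the K\"unneth formula. No $\Tor^\Lambda_1$ terms contribute, since the groups being described are torsion-free. Modulo $\hbar$, the class $\theta$ is the ordinary external product of the classes for genus one, which gives (3).
\end{proof}

\subsection{Definition and classical limit}
Let $M$ be a spin manifold with a Heegaard splitting. Choose a framing $f$ of $\Sigma$ inducing the given spin structure. Theorem~\ref{thm:handlebody} then applies to both handlebodies. Take $\tau$ for $H_1$, and take $D$ and $\theta$ for $H_2$. Since $\Delta$ is free over $A_L$, we have $D=\Delta\Lot_{A_L}N_{2,L}$. So we obtain
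\begin{equation}\label{eq:ind}
N_{1,L}\Lot_{A_L}N_{2,L}\xrightarrow{\ \tau\ }N_1\Lot_AD[-gn]\xrightarrow{\ \theta\ }N_1\Lot_AN_2.
\end{equation}
The characters $\pm g\delta$ cancel, so on $H_0$ this sends $U_L$-invariants to $U_P$-invariants. In an object of $\Rep_q(G)$, every $U_P$-invariant vector is $U$-invariant.

\begin{defn}\label{def:ind}
\emph{Parabolic induction} $\ind_P\colon\Sk_L(M)\to\Sk_G(M)$ is the map on invariants in $H_0$ induced by \eqref{eq:ind}, under the identifications (S3).
\end{defn}

\begin{lemma}\label{lem:classical}
Modulo $\hbar$, the map \eqref{eq:ind} factors as a quasi-isomorphism onto
\[
\big(N_1/\hbar\Lot_{A/\hbar}\RG_Z(N_2/\hbar)\big)_0,
\]
followed by the map which forgets supports.
\end{lemma}

\begin{proof}
All objects in this proof are taken modulo $\hbar$. We have $\Delta=\Oc(Z)$, and $N_1\Lot\Oc(Z)$ has degrees $\le gd$.

Let $Y$ be a graded module supported on $Z$, with degrees $\le j$. It has an exhaustive increasing filtration whose subquotients are $\Oc(Z)$-modules. As $\Oc(Z)$ has degrees $\le0$, each subquotient has a free resolution over $\Oc(Z)$ with all generators in degrees $\le j$. Hence $N_1\Lot Y$ has degrees $\le j+gd$.

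Apply this to the kernel and cokernel of the map in Theorem~\ref{thm:handlebody}(3). It follows that $\theta$ identifies $(N_1\Lot D)_{gd}[-gn]$ with the displayed complex. By Theorem~\ref{thm:handlebody}(1), $\tau$ identifies the former with the source of \eqref{eq:ind}.
\end{proof}

\subsection{Invariance and transitivity}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with (3), for an arbitrary Heegaard splitting of $S^3$. The supports of $N_1/\hbar$ and $N_2/\hbar$ meet transversally in a single point, and this point lies in $Z$. So forgetting supports is an isomorphism. By Lemma~\ref{lem:classical}, the map $\ind_P\colon\Lambda\to\Lambda$ is non-zero modulo $\hbar$, and hence is a unit.

\smallskip
(1) For a fixed $f$, the morphisms $\tau$ and $\theta$ are unique up to units. By Lemma~\ref{lem:spin}, changing $f$ within its spin structure changes $\pi_f$ by conjugation by an invariant unit $u$. The modules $N_{1,L}$ and $N_{2,L}$ are then transported by $x\mapsto xu^{-1}$ and $y\mapsto uy$. These maps induce the identity on the tensor product. So $\ind_P$ is independent of $f$, up to a unit.

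The construction is natural for diffeomorphisms. Ambient isotopies act trivially on skein modules, and can move the removed disk and its gate anywhere on the Heegaard surface. By the Reidemeister--Singer theorem, it remains to consider a stabilization near the gate.

So let $\Sigma''$ carry the genus one splitting of $S^3$, and use the product resolutions and product classes from the proof of Theorem~\ref{thm:handlebody}. The second arrow of \eqref{eq:ind} is induced by the pairing
\[
(C\ot_AQ)\ot\Psi\longrightarrow C\ot_AN_2.
\]
By \eqref{eq:kunneth1} and \eqref{eq:kunneth2}, it is computed by pairing the doubly primed factors, braiding the result past $\Psi'$, and then pairing the primed factors. By (3), the first step sends the empty $L$-skein to a unit multiple of the empty $G$-skein in $S^3$. This vector is $U$-invariant, so it braids trivially. The only other braidings are between invariant vectors and the lines $\delta$, or between two such lines, and they contribute a fixed power of $t$. Hence $\ind_P(x\ot\emptyset)=\ind_P(x)\ot\emptyset$, up to a unit independent of $x$.

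\smallskip
(2) Let $P''=P'\cap L$. In this part, single and double primes mark the objects attached to $P'\subset G$ and $P''\subset L$. We have $\pi'_f=\pi''_f\circ\pi_f$, and we claim that
\begin{equation}\label{eq:transitive}
\Delta\ot_{A_L}\Delta''\cong\Delta'.
\end{equation}
The left side is a cyclic $A$-module whose relations hold in $\Delta'=\Fc_{P'}^{\ot2g}$. By Proposition~\ref{prop:wall} it equals $\mathcal R^{\ot2g}\ot\Delta''$, and so it has no positive degrees for the grading attached to $P'$. It is therefore also a quotient of $\Delta'$, which proves the claim. The tensor product in \eqref{eq:transitive} agrees with the derived one.

We may now compose $\theta$ with $\Delta\ot\theta''$, and $\tau\Lot\Delta''$ with $\tau''$. We have $n'=n+n''$ and $\delta'=\delta+\delta''$. By Theorem~\ref{thm:handlebody} and \eqref{eq:end}, the composites are $c_1\theta'$ and $c_2\tau'$ for some $c_1,c_2\in\Lambda$. Hence
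\[
\ind_P\circ\ind_{P''}=\pm c_1c_2\ind_{P'}.
\]
Each $c_i$ involves only one handlebody, so up to a unit it depends only on $g$. For a genus $g$ splitting of $S^3$, all three induction maps are units. Thus $c_1$ and $c_2$ are units.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hall}]
Fix a Heegaard splitting and a framing. For a product of groups, all our algebras and modules are tensor products. In particular $\Sk_{\GL_a\times\GL_b}=\Sk_{\GL_a}\ot\Sk_{\GL_b}$.

Call a pair $(\tau,\theta)$, taken modulo $(\tau,\theta)\sim(c\tau,c^{-1}\theta)$, a \emph{normalization}. Normalizations form a torsor under $\Lambda^\times$, and each of them determines $\ind_P$ exactly. By the proof of transitivity, normalizations can be composed. They also have external products for products of groups. Composition is associative and compatible with external products. Here the Koszul signs for $\tau$ and for $\theta$ cancel, as the two have opposite homological degrees.

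Choose a normalization $\ell_a$ for the Borel subgroup of each $\GL_a$, taking the identity for $a\le1$. Normalize the product in ranks $a,b$ by the unique $\ell_{a,b}$ such that
\[
\ell_{a,b}\circ(\ell_a\boxtimes\ell_b)=\ell_{a+b}.
\]
Both $\ell_{a+b,c}\circ(\ell_{a,b}\boxtimes1)$ and $\ell_{a,b+c}\circ(1\boxtimes\ell_{b,c})$ give $\ell_{a+b+c}$ when composed with $\ell_a\boxtimes\ell_b\boxtimes\ell_c$. So they are equal, and the product is associative. The unit is $1\in\Sk_{\GL_0}(M)=\Lambda$.
\end{proof}

\section{Skeins supported on reducible local systems}\label{sec:supports}

\subsection{Localization and supports}
Let $h\in\Oc(G^{2g})$. Commutators in $A$ are divisible by $\hbar$, so the powers of any lift of $h$ form an Ore set in $A/\hbar^r$. For an $A$-module $Y$ without $\hbar$-torsion, put
\[
Y\{h\}=\varprojlim_r\,(Y/\hbar^r)[h^{-1}].
\]
Let $C$ be a resolution of $N_1$ as in Section~\ref{sec:heegaard}. We define $\Kc_G$ by assigning the complex $C\ot_AN_2\{h\}$ to the open set $\{h\ne0\}$.

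These complexes are derived $\hbar$-complete. A map between such complexes is a quasi-isomorphism if and only if it is one modulo $\hbar$. Hence $\Kc_G$ satisfies \v Cech descent and is supported on $R_G\subset G^{2g}$. Cohomology with supports is computed by finite \v Cech complexes. When $h$ is homogeneous, the part of degree zero is a direct summand of the sections over $\{h\ne0\}$.

\begin{proof}[Proof of Theorem~\ref{thm:supports}]
We have $R_P=R_G\cap Z$, and $Z$ is cut out by finitely many homogeneous functions $h$ of positive degree. For these $h$ we have $D\{h\}=0$. So, after localization, $\theta$ lifts to cohomology with supports in $Z$. The completion of \eqref{eq:ind} therefore lifts to a map
\[
\RG(R_L,\Kc_L)\longrightarrow\RG_{R_P}(R_G,\Kc_G)_0.
\]
Modulo $\hbar$, this is the quasi-isomorphism of Lemma~\ref{lem:classical}.
\end{proof}

\begin{remark}\label{rem:components}
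If $h$ has degree zero, then $D\{h\}$ is the completion of $\Delta\ot_{A_L}N_{2,L}\{h\}$, as one checks modulo $\hbar$. So the quasi-isomorphism commutes with localization at $h$. In particular, it matches the summand belonging to a connected component of $R_L$ with the summand belonging to its preimage in $R_P$.
\end{remark}

\subsection{Rigid local systems}
Let $\rho$ be rigid, with centralizer $H$. Its orbit $\Omega=G/H$ is closed, since $\rho$ is completely reducible. It is open and reduced in $R_G$, since $H^1(M;\g_\rho)=0$. Near $R_G$, the Poisson structure on $G^{2g}$ is symplectic and the supports of $N_1/\hbar$ and $N_2/\hbar$ are Lagrangian \cite{GJS}. They intersect cleanly along $\Omega$.

We use the following description of a clean intersection \cite{BaG,BF}. Over $\Omega$ we have
\[
H_i(\Kc_G/\hbar)=\textstyle\bigwedge^iT_\Omega,
\]
and the Bockstein differential is a Batalin--Vilkovisky operator for the Schouten bracket. In other words, it is the divergence operator of a flat connection on the canonical bundle of $\Omega$.

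In our case this connection is $G$-invariant. There is only one invariant flat connection: since $H$ contains the center of $G$, there is no non-zero closed invariant $1$-form on $\Omega$. The form on $\g$ gives an invariant volume form on $\Omega$, defined up to sign. So the Bockstein complex is the de Rham complex of the corresponding sign local system $\oo$, shifted by $k=\dim\Omega$.

The variety $\Omega$ is a real vector bundle over a compact real form $\Omega_c=G_c/H_c$, equivariantly for $G_c$. On $\Omega_c$, the system $\oo$ is the orientation system. Therefore
\begin{equation}\label{eq:poincare}
H^{k-i}(\Omega;\oo)=H_i(\Omega_c;\C).
\end{equation}
This group is $\C$ for $i=0$. It vanishes for $i<0$, and also for $i=1$, as $\pi_1\Omega_c$ is finite.

Let $\Kc'$ be the \emph{d\'ecalage} of $\Kc_G$. On each principal open set, its term in homological degree $i$ consists of those $x\in\hbar^{-i}(\Kc_G)_i$ with $dx\in\hbar^{-i+1}(\Kc_G)_{i-1}$. The inclusion $\Kc_G\subset\Kc'$ becomes an equality after inverting $\hbar$. By \cite[\S6]{BMS}, the complex $\Kc'$ is derived complete, and $\Kc'/\hbar$ is naturally quasi-isomorphic to the Bockstein complex. In particular $\Kc'$ again satisfies \v Cech descent.

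By \eqref{eq:poincare}, the module $H_0\RG(\Omega,\Kc')$ is free of rank one over $\Ch$, and it is generated by the empty skein. We define $z_\rho$ as the composite
\[
\Sk_G(M)\longrightarrow H_0\RG(\Omega,\Kc_G)\longrightarrow H_0\RG(\Omega,\Kc')=\Ch.
\]
Modulo $\hbar$ it averages a function over $\Omega_c$, so it evaluates invariant functions at $\rho$.

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
The fixed locus of $\eta$ in $\Omega$ is a finite union of $L$-orbits $Y_\sigma$, indexed by the classes $\sigma$ in the statement. Each $\sigma$ is rigid for $L$. The preimage $Z_\sigma$ of $Y_\sigma$ in $R_P$ is its attracting set in $\Omega$, a bundle of affine spaces over $Y_\sigma$. The remaining components of $R_P$ do not meet $\Omega$.

By Theorem~\ref{thm:supports} and Remark~\ref{rem:components}, $z_\rho\circ\ind_P$ is the sum over $\sigma$ of the functionals
\begin{equation}\label{eq:local}
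H_0\RG(Y_\sigma,\Kc_L)\cong H_0\RG_{Z_\sigma}(\Omega,\Kc_G)_0\longrightarrow\Ch.
\end{equation}
The source has rank one, and $z_\sigma$ maps it onto $\Ch$. So \eqref{eq:local} equals $c_\sigma z_\sigma$ for some $c_\sigma\in\Ch$.

It remains to show that $c_\sigma\ne0$. The target of \eqref{eq:local} has degree zero, and $\Kc_G$ and $\Kc'$ agree after inverting $\hbar$. So it suffices to prove that
\[
H_0\RG_{Z_\sigma}(\Omega,\Kc')\longrightarrow H_0\RG(\Omega,\Kc')
\]
is surjective. Let $s$ be the codimension of $Z_\sigma$. The weights of $\eta$ on the tangent space of $\Omega$ at $\sigma$ are symmetric, so $\dim Y_\sigma=k-2s$. By the Thom isomorphism,
\[
H_i\RG_{Z_\sigma}(\Omega,\Kc'/\hbar)=H^{k-i}_{Z_\sigma}(\Omega;\oo)=H^{\dim Y_\sigma-i}(Y_\sigma;\oo).
\]
This vanishes for $i<0$, as $Y_\sigma$ is affine. By completeness, every class with $i=0$ then lifts to $\Kc'$. We are reduced to the surjectivity of
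\begin{equation}\label{eq:gysin}
H^k_{Z_\sigma}(\Omega;\oo)\longrightarrow H^k(\Omega;\oo).
\end{equation}

Take $\sigma$ as the base point of $\Omega$, and choose the compact forms so that $H_c$ contains $\eta(S^1)$. The real structure of $\Omega$ fixes $\Omega_c$ and reverses the flow of $\eta(\mathbb R_{>0})$. So a point of $\Omega_c\cap Z_\sigma$ has a limit under $\eta$ in both directions. As $\Omega$ is affine, such a point is fixed. At a fixed point, the real structure exchanges the positive and negative weight spaces. Hence $\Omega_c$ meets $Z_\sigma$ transversally, along $Y_c=\Omega_c\cap Y_\sigma$.

Taking fixed points of $\eta(S^1)$ in the vector bundle $\Omega\to\Omega_c$ shows that $Y_\sigma$ retracts onto $Y_c$. So restriction to $\Omega_c$ and Poincar\'e duality identify \eqref{eq:gysin} with $H_0(Y_c;\C)\to H_0(\Omega_c;\C)$. This map is surjective, since $\Omega_c$ is connected and $\sigma\in Y_c$.
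\end{proof}

\begin{cor}\label{cor:skew}
Let $\rho_i$ be pairwise non-isomorphic irreducible local systems on $M$ such that $H^1(M;\rho_i^*\ot\rho_j)=0$ for all $i,j$. Then $\mathbf H(M)\ot\CCh$ surjects onto a skew polynomial ring
\[
\CCh\langle x_i\rangle/(x_ix_j-c_{ij}x_jx_i)_{i<j},\qquad c_{ij}\ne0,
\]
in which $x_i$ lies in the graded piece indexed by the rank of $\rho_i$.
\end{cor}

\begin{proof}
All finite direct sums $\rho$ of the $\rho_i$ are rigid. There are finitely many of each rank, and the functionals $z_\rho$ are linearly independent modulo $\hbar$. By Theorem~\ref{thm:rigid},
\[
z_\rho(xy)=\sum_{\rho'\oplus\rho''\cong\rho}c_{\rho',\rho''}\,z_{\rho'}(x)\,z_{\rho''}(y),\qquad c_{\rho',\rho''}\ne0.
\]
So their common kernel is an ideal. The quotient is graded by the free commutative monoid on the $\rho_i$. Its graded pieces are one-dimensional, and products of non-zero homogeneous elements are non-zero. Such an algebra is a skew polynomial ring.
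\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Integral homology spheres}
Here the spin structure is unique, and $\Sk_T(M)$ is generated by the empty skein. So $\ind_B(\emptyset)$ spans a canonical line in the generic skein module. It is a finite linear combination of skeins, with coefficients rational in $t$. By Theorem~\ref{thm:rigid}, the functional of the trivial local system is non-zero on it, while the functional of every other rigid local system vanishes on it to all orders in $\hbar$.

\subsection{Spherical manifolds}
If $\pi_1M$ is finite, then every local system is rigid. The $z_\rho$ then identify the completed skein module with a free $\Ch$-module, since they do so modulo $\hbar$. Hence the completed generic Hall algebra is exactly a skew polynomial ring, with one generator for each irreducible representation of $\pi_1M$.

\subsection{Hyperbolic rational homology spheres}
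Lift the holonomy to $\SL_2(\C)$, and let $\rho_i$ be its $i$-th symmetric power, for $i\ge0$. We have $H^1(M;\rho_i)=0$ for $i\ge1$ by Raghunathan's theorem \cite{Rag}, and for $i=0$ by assumption. Each $\rho_i^*\ot\rho_j$ is a sum of symmetric powers, so Corollary~\ref{cor:skew} applies. Thus $\mathbf H(M)\ot\CCh$ has a skew polynomial quotient with one generator in each positive rank.

\end{document}
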